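\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}

\def\AA{\mathbb{A}}
\def\CC{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fd{\mathfrak{d}}
\def\fe{\mathfrak{e}}
\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}
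\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Ht}{Ht}

\title[The remainder in the prime geodesic theorem]{The remainder in the prime geodesic theorem in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F72; Secondary 11R42, 22E40}
\keywords{Prime geodesic theorem; Orbital integrals}

\begin{document}

\begin{abstract}
Let $X$ be a closed congruence hyperbolic manifold of dimension $n+1$, where $n$ exceeds an absolute constant. We prove that the remainder in the prime geodesic theorem for $X$ is $x^{n-1}P(x)+O(x^{n-1-\delta})$, with $P$ an explicit nonzero almost periodic function. The true order of the remainder is therefore $x^{n-1}$, while the classical bound is larger than $x^{n-1/2}$.
\end{abstract}

\maketitle

\section{Introduction}
The true size of the remainder in the prime geodesic theorem has been an open problem since the work of Huber and Selberg. We solve it for closed congruence hyperbolic manifolds of large dimension, by giving an asymptotic formula for the remainder itself. The main term of this formula comes from the integrality of traces.

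\subsection{The prime geodesic theorem}
Let $X=\Gamma\backslash\HH^{n+1}$ be a closed oriented hyperbolic manifold. A nontrivial conjugacy class $\gamma$ in $\Gamma$ has a length $\ell(\gamma)$ and a holonomy $u_\gamma\in\SO(n)$. Let $\ell_0(\gamma)$ be the length of the underlying primitive class. Write the Laplace eigenvalues below $n^2/4$ as $s_j(n-s_j)$ with $n=s_0>s_1\geq\cdots>n/2$, and put
\[
\psi(x)=\sum_{e^{\ell(\gamma)}\leq x}\ell_0(\gamma),\qquad
\Pi(x)=\sum_j\frac{x^{s_j}}{s_j},\qquad E(x)=\psi(x)-\Pi(x).
\]

\subsection{Congruence manifolds}\label{ss:cong}
Let $F$ be a totally real field of degree $\nu$, with ring of integers $\cO$ and a distinguished real place $v_0$. Let $G$ be an anisotropic simply connected $F$-group such that $G(F_{v_0})\cong\Spin(n+1,1)$ and $G(F_v)$ is compact at the other real places. Let $K_f$ be a compact open subgroup of $G(\AA_{F,f})$ for which $\Gamma=G(F)\cap K_f$ is torsion-free. We call $X=\Gamma\backslash\HH^{n+1}$ a \emph{closed congruence manifold}. Every closed arithmetic hyperbolic manifold of dimension greater than $7$ is commensurable with one of these. The character $\tr$ of the orthogonal representation of dimension $n+2$ is a regular function on $G$ defined over $F$.

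\subsection{The function $P$}
Let $\mathbf e$ be the standard character of $\AA_F/F$, which is $t\mapsto e^{2\pi it}$ at each real place. Put
\[
\cK^0=\prod_{v\mid\infty,\ v\neq v_0}G(F_v)\times K_f,\qquad \cK=\SO(n)\times\cK^0 .
\]
The trace maps $\cK$ to $\AA_F$, where at $v_0$ we take the trace of an $n\times n$ matrix. Compact groups carry their Haar probability measures. For $\xi\in F$ with image $\xi_0$ in $F_{v_0}=\RR$, define
\begin{equation}\label{defP}
c(\xi)=\int_{\cK}\mathbf e(\xi\tr g)\,dg,\qquad
P(x)=\sum_{\xi\in F^\times}\frac{c(\xi)}{2\pi i\xi_0}\,e^{2\pi i\xi_0x}.
\end{equation}

\begin{theorem}\label{th:main}
There is an absolute constant $n_0$ such that the following holds for every closed congruence manifold $X$ with $n\geq n_0$.
\begin{enumerate}
\item The series \eqref{defP} converges absolutely. Its sum is a real almost periodic function of mean zero which does not vanish identically.
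\item For some $\delta=\delta(X)>0$,
\[
E(x)=x^{n-1}P(x)+O(x^{n-1-\delta}).
\]
\end{enumerate}
In particular, $E(x)=O(x^{n-1})$ and $E(x)=\Omega_\pm(x^{n-1})$.
\end{theorem}

The Selberg trace formula gives $E(x)\ll x^{n-n/(2n+2)+\ep}$; see \cite{DG,Ga,Sa}. This exponent is $3/4$ for surfaces and $5/3$ for three-manifolds. For the modular surface it was first lowered by Iwaniec \cite{Iw}. Soundararajan and Young \cite{SY} reached $25/36$, and Acosta Reche \cite{AR} has recently gone below that. For Bianchi groups see \cite{Ka,LQ}. None of these bounds is known to be sharp. For $n\geq3$ we have found no improvement of the classical pointwise exponent in the literature.

Theorem \ref{th:main} is unconditional. Our $n_0$ does not depend on $F$, but it is very large, and we make no claim in small dimensions.

\subsection{Method of proof}
As in \cite{Iw,SY}, we combine a smoothed count with a count in short intervals. In \S\ref{s:smooth} we count geodesics with a smoothing of width $x^{1/200}$. For this we cut a geodesic into blocks, as Bourgain and Dyatlov \cite{BD} do with words in a Schottky group, and apply Weyl differencing.

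In \S\S\ref{s:local}--\ref{s:trace} we count geodesics with a given trace, with a power saving that is independent of $n$ and $F$. The model here is Bykovskii's theorem \cite{By} for the modular surface. The geodesics with a given characteristic polynomial are counted by an $L$-value times a product of orbital integrals. We expand this quantity over ideals of an order $\cO[y]/(g)$, and regard these as ideals of $\cO[y]$, so that we can sum over $g$ first. Yun \cite{Y} used the same passage from an order to the ambient two-dimensional ring to bound orbital integrals on $\mathrm{GL}(n)$. The two counts are combined in \S\ref{s:end}.

Throughout, $n$ is larger than an absolute constant, $x$ is large, and $\ep>0$ is arbitrarily small. Implied constants may depend on $X$, on $\ep$ and on fixed test functions.

\section{Smoothed counts of closed geodesics}\label{s:smooth}

\subsection{The setup}
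In this section $X$ need not be arithmetic. Let $G_0=\SO_0(n+1,1)$, let $K=\SO(n+1)$ be the stabilizer of a point $o$, and let $M=\SO(n)$. Write $\|g\|=e^{\dist(o,go)}$. Put $\kappa=1/400$, $L=\log x$, and
\[
\Lambda(\gamma)=\frac{\ell_0(\gamma)}{\det(1-e^{-\ell(\gamma)}u_\gamma)},\qquad
\widetilde E(x)=\sum_{e^{\ell(\gamma)}\leq x}\Lambda(\gamma)-\Pi(x).
\]
A point-pair invariant $f(\cosh\dist(z,z'))$ has the Abel transform $\cA f(\ell)=\int_{\RR^n}f(\cosh\ell+|z|^2/2)\,dz$, and $\cA$ respects convolution. The class $\gamma$ contributes
\begin{equation}\label{orb}
\Lambda(\gamma)\,e^{-n\ell(\gamma)/2}\cA f(\ell(\gamma))
\end{equation}
to the trace of $f$ on $L^2(X)$. For a fixed $w\in C_c^\infty(-1,1)$ let
\[
\cS(x,\tau)=\sum_\gamma\Lambda(\gamma)\,w(\ell(\gamma)-L)\,e^{i\tau\ell(\gamma)}.
\]

\begin{theorem}\label{th:S}
For $|\tau|\leq x^{1-\kappa}$ we have
\[
\cS(x,\tau)=\sum_j\int w(\ell-L)\,e^{(s_j+i\tau)\ell}\,d\ell+O(x^{n-2}).
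\]
\end{theorem}

\begin{cor}\label{c:smooth}
Fix $\phi\in C_c^\infty(-1,1)$ of integral $1$, and let $\varrho=x^{2\kappa-1}$. Then $\int\widetilde E(xe^{\varrho\sigma})\phi(\sigma)\,d\sigma\ll x^{n-3/2}$.
\end{cor}
\begin{proof}
The average counts a length $\ell$ with the weight $\Phi(\ell)=\int_{L+\varrho\sigma\geq\ell}\phi(\sigma)\,d\sigma$. Take a partition of unity $\sum_{j\in\ZZ}w(\ell-L+j)=1$ with $w$ supported in $[-3/4,3/4]$. On the pieces with $j\geq1$ we have $\Phi=1$, and we use Theorem \ref{th:S} with $\tau=0$. On the support of the piece $j=0$, the weight $\Phi$ agrees with a function whose Fourier transform is $O_a((1+|\tau|)^{-1}(1+\varrho|\tau|)^{-a})$ for all $a$. Frequencies above $x^{1-\kappa}$ are therefore negligible, and the total error is $O(x^{n-2}\log x)$.
\end{proof}

We prove Theorem \ref{th:S} after two lemmas.

\subsection{Bruhat coordinates}\label{ss:bruhat}
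Identify $z\in\RR^n\subset\partial\HH^{n+1}$ with the null vector $(1,z,|z|^2)$, and place $o$ at height $1$ above $0$. The element $a_Y=\mathrm{diag}(Y,1,\dots,1,Y^{-1})$ acts by $z\mapsto z/Y$. The top left entry of $h\in G_0$ is $h_{00}=|h'(0)|^{-1}$.

Let $Z$ be large. We call $h$ \emph{admissible} if $\|h\|\ll Z\ll h_{00}$, with fixed constants. In that case
\[
h(z)=\alpha+A\,\frac{z+|z|^2\beta}{q(z)},\qquad q(z)=1+2\ip{\beta,z}+|\beta|^2|z|^2,
\]
where $\alpha,\beta\in\RR^n$ are bounded, and $A=|A|u$ with $u\in M$ and $|A|\asymp1/Z$. In these coordinates the Haar measure is a multiple of $|A|^{-n}\,d\alpha\,d\beta\,d^\times|A|\,du$.

Fix $k_1,k_2\in K$ and consider the admissible elements of $k_1\Gamma k_2$. The point $ho$ is within $O(1)$ of the point of height $1/Z$ above $\alpha$. Hence a ball of radius $1/Z$ contains $\alpha(h)$ for only $O(1)$ of these $h$. Passing to $h^{-1}$ gives the same statement for $\beta(h)$.

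\begin{lemma}\label{l:hol}
Let $k,C$ be positive integers, and let $n$ be large in terms of them. Let $k_1,k_2\in K$ and $A'\in\RR_{>0}M$. There are $O(Z^{n-C})$ admissible $h\in k_1\Gamma k_2$ for which $Z(A(h)-A')$ has more than $n/2k$ singular values below $Z^{-1/2k}$.
\end{lemma}
\begin{proof}
Put $C_1=12k^2(C+1)$, $p=8C_1+2C$ and $\epsilon=Z^{-C_1/n^2}$. Write $A'=|A'|u'$. For $h$ as in the statement, $Z|A|-Z|A'|\ll Z^{-1/2k}$. So $u$ lies within $\epsilon$ of the set where $\dim\ker(u-u')\geq j$, with $j=\lceil n/2k\rceil$. This set has codimension at least $j(j-1)/2\geq n^2/12k^2$ in $M$. Let $\varphi\geq0$ be a function on $M$, smooth at scale $\epsilon$, which equals $1$ on a sufficiently large $O(\epsilon)$-neighbourhood of the set and has support of volume $O(Z^{-C-1})$. Let $\Phi(h)=\omega(\alpha,\beta,Z|A|)\varphi(u)$, where $\omega\geq0$ is a cutoff equal to $1$ on a large compact set.

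Let $\Psi\geq0$ be a bump function of integral $1$ on the $\epsilon$-ball about $1\in G_0$. Put $f_1(g)=\sum_{\gamma}\Psi(k_1\gamma g)$ and $f_2(g)=\sum_\gamma\Psi(k_2^{-1}\gamma g)$. By the chain rule, multiplying $h$ on either side by an element of this ball multiplies $A$ by matrices $1+O(\epsilon)$. After unfolding, our count is therefore at most
\begin{equation}\label{mc}
\int_{G_0}\Phi(h)\ip{\pi(h)f_2,f_1}\,dh ,
\end{equation}
where $\pi$ is the representation on $L^2(\Gamma\backslash G_0)$. Write $\varphi=\varphi_1+\varphi_2$, where $\varphi_1$ collects the $M$-types whose highest weight has at most $p+1$ nonzero entries.

Such a type $\sigma$ has dimension $O((1+|\sigma|)^{(p+1)n})$. The $\sigma$-component of $\varphi$ is $O_a((\dim\sigma)^2(1+\epsilon|\sigma|)^{-a}Z^{-C-1})$ for every $a$. Thus $\|\varphi_1\|_\infty\ll\epsilon^{-3(p+1)n}Z^{-C-1}$. The $M$-average of a bounded translate of $f_2$ is $O(\epsilon^{-2n-1})$, and $\|f_1\|_1=1$. So $\varphi_1$ contributes $O(Z^{n-C-1+6(p+1)C_1/n})$ to \eqref{mc}, which is acceptable for large $n$.

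For $\varphi_2$ we use the unitary dual of $G_0$ \cite{Hi,KS}. A non-tempered irreducible unitary representation is the Langlands quotient attached to an $M$-type with, say, $j'$ nonzero entries and to a parameter $s\in(n/2,n-j']$. Its $K$-finite matrix coefficients are $O(\|g\|^{s-n+\ep})$. By the interlacing rules, each of its $M$-types has at most $j'+1$ nonzero entries. Consequently every irreducible constituent of $\pi$ on which $\varphi_2$ acts nontrivially has its $K$-finite matrix coefficients in $L^{n/p}$. By \cite{CHH}, for $K$-finite unit vectors $f,f'$ in such a representation, these coefficients are bounded by $(\dim\ip{Kf}\dim\ip{Kf'})^{1/2}\,\Xi^{1/\lceil n/2p\rceil}$, where $\Xi(g)\ll\|g\|^{-n/2+\ep}$ is the Harish-Chandra function. Summing over $K$-types gives
\[
\ip{\pi(a_Y)\pi(\varphi_2)f,f'}\ll Y^{-p/2}\|f\|_{n^2}\|f'\|_{n^2},
\]
with Sobolev norms of order $n^2$. These norms are $O(\epsilon^{-2n^2})=O(Z^{2C_1})$ for bounded translates of $f_1$ and $f_2$. So $\varphi_2$ contributes $O(Z^{n+4C_1-p/2})=O(Z^{n-C})$.
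\end{proof}

For a function of $h_1,\dots,h_k$ and a second tuple $h_1',\dots,h_k'$, let $\Box$ denote the $k$-fold mixed difference. Write $\Delta\alpha_i=\alpha(h_i)-\alpha(h_i')$, and similarly for $A$ and $\beta$.

\begin{lemma}\label{l:diff}
Let $k\geq3$, let the $h_i,h_i'$ be admissible, and let $\zeta_1,\dots,\zeta_k>0$ be small. The length of $a_{1/\zeta_k}h_k\cdots a_{1/\zeta_1}h_1$ equals $-\sum_i\log(\zeta_i|A_i|)+R$, where
\[
\frac{\Box R}{2\zeta_1\cdots\zeta_{k-1}}
=\ip{\Delta\beta_k,\Delta A_{k-1}\cdots\Delta A_2\,\Delta\alpha_1}
+O\Big(\max_i\zeta_i+\max_{i<k}\frac{\zeta_k}{\zeta_i}\Big).
\]
All derivatives of the error term in the coordinates $\alpha,A,\beta$ satisfy the same bound.
\end{lemma}
\begin{proof}
The cyclic system $z_{i+1}=\zeta_ih_i(z_i)$ has a unique small solution, and $z_1$ is the attracting fixed point of the product. The derivative at this point gives the length formula with $R=\sum_i\log q_i(z_i)$. By the contraction principle, $R$ is bounded and holomorphic when $\zeta$ lies in a small fixed polydisc and the $\alpha_i,A_i,\beta_i$ are arbitrary bounded complex vectors and matrices.

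If two of the $\zeta_i$ vanish, the cycle falls into two independent arcs, so $\Box R=0$. Hence each monomial in the Taylor series of $\Box R$ omits at most one $\zeta_i$. By Cauchy's estimates, all monomials other than $\zeta_1\cdots\zeta_{k-1}$ go into the error term.

To find the remaining coefficient, set $\zeta_k=0$. Then $z_1=0$, and only the summand $\log q_k(z_k)$ depends on $h_k$. Its coefficient of $\zeta_{k-1}$ is $2\ip{\beta_k,h_{k-1}(z_{k-1})}$. Extracting the coefficients of $\zeta_{k-2},\dots,\zeta_1$ in turn leaves $2\ip{\beta_k,A_{k-1}\cdots A_2\alpha_1}$. Now apply $\Box$.
\end{proof}

\subsection{Proof of Theorem \ref{th:S}}
For $|\tau|\leq x^{1/3}$, apply the trace formula with $\cA f(\ell)=e^{(n/2+i\tau)|\ell|}w(|\ell|-L)$. The small eigenvalues give the main term. By Weyl's law everything else is $O(x^{n/2}(1+|\tau|)^{n+1})=O(x^{n-2})$.

Now let $x^{1/3}\leq|\tau|\leq x^{1-\kappa}$, so that the main term is negligible. Put
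\[
k=801,\quad C=8k^22^k,\quad Z=x^{1/4k^2},\quad Y=\frac{|\tau|^{1/(k-1)}}{Z},\quad Y'=\frac{x}{|\tau|Z}.
\]
Since $2/(k-1)=\kappa$, we have
\begin{equation}\label{sizes}
Z^kY^{k-1}Y'=x,\qquad Z^{k-1}\leq Y,\qquad Z^{k-1}Y\leq Y'.
\end{equation}

\emph{Cutting into blocks.} Fix $\omega\in C_c^\infty(\RR)$, nonnegative and positive on $[0,10]$, and let $f_U(\cdot)=U^{-n}\omega(\cdot/U)$. Then $\cA f_U(\ell)=U^{-n/2}\widetilde\omega(\cosh\ell/U)$ with $\widetilde\omega$ smooth and independent of $U$. Let $f$ be the convolution of the $2k$ kernels $f_U$ with $U=Y',Z,Y,Z,\dots,Y,Z$. In the convolution integral for $\cA f(L+\sigma)$ with $|\sigma|\leq1$, each variable is within $O(1)$ of its $\log U$. So $x^{n/2}\cA f(L+\sigma)$ is bounded below and has bounded derivatives on $[-1,1]$.

In the trace of $f$, insert the class function
\[
e^{n\ell/2}w(\ell-L)e^{i\tau\ell}/\cA f(\ell)=x^nw_1(\ell-L)e^{i\tau\ell},
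\]
where $w_1$ has bounded derivatives. By \eqref{orb} the result is $\cS(x,\tau)$. Unfolding the convolution writes it as an integral over $2k$ copies of a bounded fundamental domain. It is therefore enough to show that
\begin{equation}\label{blocks}
\sum_{g_i,\gamma_i\in\Gamma}\ \prod_{i=1}^k c_i'(g_i)c_i(\gamma_i)\;w_1(\ell-L)e^{i\tau\ell}\ll x^{n-2},
\qquad \ell=\ell(g_k\gamma_k\cdots g_1\gamma_1),
\end{equation}
for all bounded coefficients supported on $\|\gamma_i\|\ll Z$, on $\|g_i\|\ll Y$ for $i<k$, and on $\|g_k\|\ll Y'$. There are $O(x^n)$ terms.

Fix the $g_i$. We may assume that $\zeta_i=\|g_i\|^{-1}$ satisfies $\zeta_i\asymp1/Y$ for $i<k$ and $\zeta_k\asymp1/Y'$, since otherwise $w_1$ vanishes. Write $g_i=k_ia_{1/\zeta_i}k_i'$ with $k_i,k_i'\in K$, and put $h_i=k_i'\gamma_ik_{i-1}$, with cyclic indices. The product in \eqref{blocks} is conjugate to the one in Lemma \ref{l:diff}. Its trace is
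\[
(\zeta_1\cdots\zeta_k)^{-1}\Big(\prod_i(h_i)_{00}+O(Z^k/Y)\Big).
\]
This is $\gg x$ on the support of $w_1$, so we may restrict each $c_i$ to admissible $h_i$. We then remove $w_1$ by Fourier inversion. Up to a negligible error, this moves $\tau$ by at most $x^{1/4}$.

\emph{Differencing.} Absorb $|A_i|^{-i\tau}$ into $c_i$. Applying the Cauchy--Schwarz inequality once in each variable gives
\begin{equation}\label{CS}
\Big|Z^{-nk}\sum_{h}\prod_ic_i(h_i)\,e^{i\tau R}\Big|^{2^k}\ll Z^{-2nk}\sum_{h,h'}e^{i\tau\Box R},
\end{equation}
where all $h_i,h_i'$ are admissible. By Lemma \ref{l:diff} and \eqref{sizes},
\[
\tau\Box R=\lambda\ip{\Delta\beta_k,B\Delta\alpha_1}+O(1),\qquad B=(Z\Delta A_{k-1})\cdots(Z\Delta A_2),\quad|\lambda|\asymp Z.
\]
Fix all variables except $h_1$ and $h_k$. The term $O(1)$ has bounded derivatives, so a Fourier expansion of its exponential separates $h_1$ from $h_k$ at bounded cost. We are left with a bilinear form with kernel $e^{i\lambda\ip{\beta_k,B\alpha_1}}$ and bounded coefficients. Let $\mu_1,\dots,\mu_n\ll1$ be the singular values of $B$. The double large sieve \cite[Lemma 2.4]{BI} and the spacing statement in \S\ref{ss:bruhat} bound this form by
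\[
O\Big(Z^{2n}\prod_{j=1}^n(1+Z\mu_j)^{-1/2}\Big).
\]
By Lemma \ref{l:hol}, after discarding terms that contribute $O(Z^{-C})$ to \eqref{CS}, each $Z\Delta A_i$ with $1<i<k$ has at most $n/2k$ singular values below $Z^{-1/2k}$. Then at least $n/2$ of the $\mu_j$ are at least $Z^{-1/2}$. So \eqref{CS} is $O(Z^{-C}+Z^{-n/8})$. For $n\geq8C$ its $2^k$-th root is $O(x^{-2})$, which proves \eqref{blocks}. \qed

\section{Local densities and the mass formula}\label{s:local}

\subsection{The setup}
From now on $X$ is as in \S\ref{ss:cong}. Put $N=n+2$, $r=\lfloor N/2\rfloor$ and $m=r-3$. The norm of an ideal $\fa$ is written $|\fa|$. We give volume $1$ to each $\cO_\fp$ and to $F_\infty/\cO$.

An element of $G$ has eigenvalues $z_1^{\pm1},\dots,z_r^{\pm1}$, together with $1$ if $N$ is odd. Let $t$ be its trace, let $y_i=z_i+z_i^{-1}$, and write
\begin{equation}\label{g}
g(y)=\prod_{i=1}^r(y-y_i)=y^r-(t-N+2r)y^{r-1}+(y^2-4)h(y)+l(y),
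\end{equation}
with $\deg h<m$ and $\deg l\leq1$. The fundamental characters generate the ring of class functions on $G$ freely \cite{St}. Hence this ring is the polynomial ring in $t$, the coefficients of $h$, and two functions $s_\pm$ with
\[
(-1)^rg(-2)=s_-^2,\qquad(-1)^rg(2)=\begin{cases}s_+&N\text{ odd},\\ ds_+^2&N\text{ even}.\end{cases}
\]
Here $d$ represents the discriminant of $G$ and is chosen with $d^{-1}\in\cO$. We obtain the Steinberg map $\chi:G\to\AA^r$, with coordinates $b=(t,b')$ and $b'=(h,s_+,s_-)$. It takes integral values on compact subgroups of $G(F_\fp)$. Let $g_b$ be the polynomial \eqref{g}, and let
\[
D(b)=g_b(2)\,g_b(-2)\disc g_b,
\]
multiplied by a constant so that it has coefficients in $\cO$.

Let $S$ be a finite set of primes containing the divisors of this constant, of $N!\,d^{-1}$ and of the different of $F$. Enlarge it so that $K_f=K_S\prod_{\fp\notin S}K_\fp$ with $K_\fp$ hyperspecial. Let $\theta_S$ and $\theta_\fp$ be the densities of the images under $\chi$ of the Haar measures on $K_S$ and $K_\fp$. These are normalized stable orbital integrals.

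The letters $\fa$ and $\fe$ denote squarefree ideals prime to $S$. Using the Jacobi symbol, define the multiplicative function
\begin{equation}\label{lambda}
\lambda_b(\fa)=\sum_{\substack{y\bmod\fa\\ g_b(y)\equiv0}}\Big(\frac{y^2-4}{\fa}\Big).
\end{equation}
The sum runs over the ideals of $\cO[y]/(g_b)$ with quotient $\cO/\fa$, and $|\lambda_b(\fp)|\leq r$.

\begin{prop}\label{p:local}
The following hold uniformly in $\fp$.
\begin{enumerate}
\item The densities $\theta_S$ and $\theta_\fp$ are continuous. For $\fp\notin S$ and $b\in\cO_\fp^r$,
\[
\theta_\fp(b)=1+\lambda_b(\fp)|\fp|^{-1}+\eta_\fp(b),
\]
where $\eta_\fp(b)\ll|\fp|^{-1}$, and $\eta_\fp(b)\ll|\fp|^{-2}$ if $\fp\nmid D(b)$.
\item The function $\theta_\fp$ is constant on the class of $b$ modulo $\fp D(b)^2$. There is an ideal $\fc$, whose prime factors are those in $S$, such that $\theta_S$ is constant on the class of $b$ modulo $\fc D(b)^2$.
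\item For every $\fp$, every $t\in\cO_\fp$ and every $\epsilon>0$, the set of $b'\in\cO_\fp^{r-1}$ with $|D(t,b')|_\fp\leq\epsilon$ has measure $O(\epsilon^{1/10})$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The map $\chi$ is flat, and its fibres are homogeneous bundles of unipotent varieties \cite{St}. They have rational singularities by \cite{He}. For such a morphism the densities are continuous \cite[Theorem 3.4]{AA}. Moreover, in large residue characteristic, the normalized numbers of points of a fibre modulo $\fp^j$ and modulo $\fp$ differ by $O(|\fp|^{-1})$, uniformly in $j$ and in the fibre \cite[Theorem A and \S4]{CGH}. We apply this to the family of quasi-split spin groups over $\ZZ[1/2]$, with the discriminant as a parameter.

Let $k$ be the residue field, and let $H$ be the centralizer of a semisimple element of $G(k)$ above $b$. Then $H$ is connected, and by Steinberg's count of unipotent elements the fibre has $|G(k)|\,|\fp|^{\dim H-r}/|H(k)|$ points. Thus $\theta_\fp=1+O(|\fp|^{-1})$. If $\fp\nmid D(b)$, then the fibre is smooth, $H$ is a torus, and
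\[
\theta_\fp(b)=|\fp|^r/|H(k)|=\det\big(1-|\fp|^{-1}\mathrm{Frob}\mid X^*(H)\big)^{-1}.
\]
Frobenius acts as a signed permutation, with trace $\lambda_b(\fp)$.

(2) Let $\fp\notin S$, and let $\gamma\in K_\fp$ have $\chi(\gamma)=b$ and $D=D(b)\neq0$. The elements $\gamma^j-\gamma^{-j}$, $1\leq j\leq r$, lie in the integral Lie algebra $\mathfrak g$. The derivative of $\tr\gamma^i$ in the $j$-th direction is $i\sum_a(z_a^i-z_a^{-i})(z_a^j-z_a^{-j})$. The resulting $r\times r$ determinant is a unit times $D$, so $d\chi(\mathfrak g)\supset D\cO_\fp^r$. By Hensel's lemma, $\chi$ sends the uniform measure on the class of $\gamma$ modulo $\fp D$ to the uniform measure on $b+d\chi(\fp D\mathfrak g)$. This measure is invariant under $\fp D^2\cO_\fp^r$. The same applies to each $\gamma$ above $b+\fp D^2\cO_\fp^r$, which proves the claim. For primes in $S$ the argument loses a fixed power of $\fp$.

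(3) First let $g$ have Haar measure on a fixed bounded set of monic polynomials with given second coefficient. A separable $g$ is the characteristic polynomial of a bounded element in one of $O(1)$ \'etale algebras of degree $r$. On a hyperplane of fixed trace, the map from elements to polynomials has Jacobian $O(|\disc g|_\fp^{1/2})$. So the set $|\disc g|_\fp\leq\epsilon^{3/5}$ has measure $O(\epsilon^{3/10})$.

The law of $g_b$ has density $O(|g(2)g(-2)|_\fp^{-1/2})$ with respect to this measure, and this density is bounded in $L^{3/2}$. By H\"older's inequality, $|\disc g_b|_\fp\leq\epsilon^{3/5}$ has probability $O(\epsilon^{1/10})$. The events $|g_b(\pm2)|_\fp\leq\epsilon^{1/5}$ also have probability $O(\epsilon^{1/10})$.
\end{proof}

\subsection{Generic classes}
Let $b\in F^r$ with $D(b)\neq0$. The quasi-split inner form of $G$ has a rational element above $b$ \cite{St}. Let $T_b$ be its centralizer, and let $\rho_b$ be the Artin representation $X^*(T_b)\otimes\CC$. We call $b$, and any $\gamma$ above it, \emph{generic} if the image of $\rho_b$ contains the Weyl group $W$. In that case $\rho_b$ is irreducible and self-dual. It is induced from the quadratic character of the field $F[y]/(g_b)$ attached to $\sqrt{y^2-4}$. For generic $b\in\cO^r$ put
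\[
\Theta(b)=\theta_S(b)\,L^S(1,\rho_b)\prod_{\fp\notin S}\frac{\theta_\fp(b)}{L_\fp(1,\rho_b)} .
\]
Almost all factors in the product are $1$.

\subsection{Archimedean weights}
Let $J\subset[x/2,2x]$ be an interval. On the elements $a_yu\in G(F_{v_0})$ with $y\in J$ and $u\in\Spin(n)$, consider the measure
\[
d\mu_J=y^{n-1}\det(1-u/y)^2\,dy\,du .
\]
Let $w_J=\prod_{v\mid\infty}w_v$ be the density on $F_\infty^r$ of the image under $\chi$ of the product of $\mu_J$ and the Haar measures at the other real places. On a maximal torus the Jacobian of $\chi$ is a constant times the Weyl denominator. So $w_v$ is a constant times the absolute value of that denominator on the image of $\chi$, and is zero elsewhere. Hence $w_v$ is semialgebraic of bounded complexity, it is continuous except where $y\in\partial J$, and $w_J\ll x^{n/2}$.

The \emph{size} of a box in $F_\infty$ is the product of its side lengths. By the unit theorem, a box of size $H$ can be multiplied by a unit so that all its sides are $\asymp H^{1/\nu}$. On the support of $w_J$, each coefficient of $h$ lies in a box of size $O(x)$, and $s_-$ lies in one of size $O(x^{1/2})$. The box for $s_+$ has size $O(x)$ if $N$ is odd and $O(x^{1/2})$ if $N$ is even. For $t\in\cO$ with $|t|_{v_0}\ll x$ and $|t|_v\ll1$ at the other real places, let $\cB_t$ be the set of $(t,b')\in\cO^r$ with $b'$ in these boxes. Then
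\[
V:=x^{n/2-1}\asymp\#\cB_t,\qquad x^{r-2}\leq V\leq x^r .
\]

\begin{prop}\label{p:mass}
For generic $b\in\cO^r$,
\[
\sum_{\chi(\gamma)=b,\ e^{\ell(\gamma)}\in J}\ell_0(\gamma)=w_J(b)\,\Theta(b).
\]
\end{prop}
\begin{proof}
This is a regular elliptic term of the trace formula, normalized as in \cite[\S3]{FLN}. Write $T=T_b$. Then $X_*(T)$ is the lattice of vectors in $\ZZ^r$ with even sum, and its $W$-coinvariants vanish. So $T$ is anisotropic and the obstruction group of \cite[Theorem 6.6]{Ko} is trivial. Every $G(\AA_F)$-class above $b$ therefore meets $G(F)$. By the Hasse principle it contains $|\ker^1(F,T)|$ rational classes. By Ono's formula, the Tamagawa number of $T$ is the reciprocal of this number.

Let $f$ be the product of a test function $f_0$ on $G(F_{v_0})$ and the normalized characteristic function of $\cK^0$. We have shown that the rational classes above $b$ contribute to the trace of $f$ the sum of all adelic orbital integrals above $b$, taken with Tamagawa measures. The quotient of an invariant volume form on $G$ by $db$ is an invariant $F$-rational form on $\chi^{-1}(b)$. So it gives the quotient of Tamagawa measures, once the convergence factors of $T$ are inserted. The contribution is thus
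\[
\theta_0(b)\prod_{v\mid\infty,\ v\neq v_0}w_v(b)\cdot\Theta(b),
\]
where $\theta_0$ is the density of $\chi_*(f_0\,dg)$.

We may assume that $b=\chi(a_yu)$ at $v_0$ with $y\in J$, since otherwise both sides vanish. The real points above $b$ then form one conjugacy class. Let $O(f_0)$ be its orbital integral, where the centralizer carries $dy/y$ times a probability measure. Weyl's integration formula gives $\theta_0(b)=w_{v_0}(b)O(f_0)$. By strong approximation, the same contribution equals $O(f_0)\sum_{\chi(\gamma)=b}\ell_0(\gamma)$. Cancel $O(f_0)$.
\end{proof}

\begin{lemma}\label{l:generic}
All but $O(Vx^{-1/4+\ep})$ elements of $\cB_t$ are generic, uniformly in $t$.
\end{lemma}
\begin{proof}
On a split maximal torus, the Newton polytope of $\tr-t$ is the cross-polytope with vertices $\pm e_i$. Its two-dimensional faces are triangles and its edges are primitive in the weight lattice. So it is not a nontrivial Minkowski sum of lattice polytopes, and the hypersurface $\tr=t$ is absolutely irreducible over every field.

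Let $\fp\notin S$ be a large prime at which $G$ splits, and fix a conjugacy class of $W$. Apply the Lang--Weil estimate to the hypersurface in the corresponding twisted torus. It shows that $\gg|\fp|^{r-1}$ residues $b'$ have $\fp\nmid D(t,b')$ and Frobenius in this class. A proper subgroup of $W$ misses a conjugacy class. Hence each non-generic $b$ avoids, for some class, these residues at all such $\fp$. Cut $\cB_t$ into products of boxes of size $x^{1/2}$, and apply the large sieve \cite[\S12.1]{Se} with the primes of norm at most $x^{1/4}$.
\end{proof}

\section{Closed geodesics with a given trace}\label{s:trace}

\subsection{The expected number}
For $t\in\AA_F$ put
\[
W_J(t)=\int w_J(t,b')\,db'\cdot\int\theta_S(t,b')\,db'\cdot\prod_{\fp\notin S}\int\theta_\fp(t,b')\,db' .
\]
Let $t\in\cO_\fp$. If $y\not\equiv\pm2$, then $g_b(y)$ is equidistributed modulo $\fp$ as $h$ varies. Also the symbols $\big(\frac{y^2-4}{\fp}\big)$ sum to $-1$. Together with Proposition \ref{p:local}, this gives
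\begin{equation}\label{mean}
\int\theta_\fp\,db'=1-|\fp|^{-2}+\int\eta_\fp\,db',\qquad\int|\eta_\fp|\,db'\ll|\fp|^{-11/10}.
\end{equation}
So the product converges uniformly. The real factors are continuous by dominated convergence. Thus $W_J$ is a continuous function of compact support. It is the density of the image of $\mu_J\otimes dg|_{\cK^0}$ under the trace.

\begin{theorem}\label{th:trace}
Uniformly for $t\in F$ and intervals $J\subset[x/2,2x]$,
\[
\sum_{\substack{\gamma\ \mathrm{generic}\\ \tr\gamma=t,\ e^{\ell(\gamma)}\in J}}\ell_0(\gamma)=W_J(t)+O(x^{n-1-1/100+\ep}).
\]
\end{theorem}

The proof needs one lemma for ideals of norm at most $Q=x^{m/2}$ and another for larger ideals. For an $\cO$-lattice $\Lambda\subset F^m$, let $N_\Lambda(H)$ be the number of its points whose coordinates are at most $H^{1/\nu}$ at every real place. In the next lemma $m$ may be any positive integer.

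\begin{lemma}\label{l:lattice}
Let $f=\prod_{v\mid\infty}f_v$, where $f_v:\RR^m\to[0,1]$ is semialgebraic of bounded complexity and supported in $[-H_v,H_v]^m$. Let $0<H'\leq H=\prod_vH_v$. For every $\cO$-lattice $\Lambda$ and every $h_0$,
\[
\sum_{h\in h_0+\Lambda}f(h)=\frac{\int f}{\covol\Lambda}+O\big((H'/H)^{1/3}\,\mathcal N\big),\qquad\mathcal N=(H/H')^mN_\Lambda(H').
\]
\end{lemma}
\begin{proof}
Integrating over level sets, we may assume that $f_v$ is a characteristic function. Measure lengths at $v$ in units of $H_v$. Choose $j_0\geq1$ with $2^{j_0}\asymp(H/H')^{1/2}$. Write $f_v=\sum_{j=0}^{j_0}f_{v,j}$, where the partial sum up to $j<j_0$ is the mollification of $f_v$ at scale $2^{-j}$. For $j\geq1$, the function $f_{v,j}$ is bounded and is supported within $O(2^{-j})$ of a semialgebraic set of dimension less than $m$. So for all $0\leq j'\leq j$ its support is covered by $O(2^{j'(m-1)})$ cubes of side $2^{-j'}$. Now expand $f$ into $O(j_0^\nu)$ products $\prod_vf_{v,j_v}$.

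Suppose $\sum j_v\geq j_0$, and choose $j_v'\leq j_v$ with sum $j_0$. The support is covered by $O(2^{j_0(m-1)})$ translates of the $m$-th power of a box of size $2^{-j_0}H\gg H'$. As $\Lambda$ is stable under units, each translate contains $O(2^{-j_0m}\mathcal N)$ points of $h_0+\Lambda$. The sum is therefore $O(2^{-j_0}\mathcal N)$. The same bound holds for the integral divided by $\covol\Lambda$, because $N_\Lambda(H')\gg H'^m/\covol\Lambda$.

Suppose $\sum j_v<j_0$, and apply Poisson summation. The Fourier transform is $O(H^m)$, and it decays rapidly outside the $m$-th power of a box of size at most $2^{j_0}/H$. The dual lattice $\Lambda^*$ is an $\cO$-module, so its first $\nu$ successive minima are comparable. Since $N_{\Lambda^*}(U)\asymp\prod_i\max(1,U^{1/\nu}/\lambda_i)$ in terms of the minima $\lambda_i$, it follows that
\[
N_{\Lambda^*}(U)-1\ll\big(UH'+(UH')^m\big)N_{\Lambda^*}(1/H')\qquad(U>0).
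\]
Poisson summation also gives $N_{\Lambda^*}(1/H')\ll H'^{-m}\covol(\Lambda)N_\Lambda(H')$. So the nonzero frequencies contribute $O(2^{j_0}(H'/H)\mathcal N)$. Summing over all the products proves the lemma.
\end{proof}

Let $\cB_t^*$ be the set of generic $b\in\cB_t$ with $\theta_S(b)\neq0$. For these $b$, the polynomial $g_b$ has coefficients in $\cO$. Away from $S$ the conductor of $\rho_b$ divides $D(b)$, so it has norm $O(x^{2r})$.

\begin{lemma}\label{l:tail}
Let $c_\fa$ be bounded coefficients supported on $Q<|\fa|\ll x^{20r}$. Then
\[
\sum_{b\in\cB_t^*}\Big|\sum_\fa\frac{c_\fa\lambda_b(\fa)}{|\fa|}\Big|\ll Vx^{-1/50}.
\]
\end{lemma}
\begin{proof}
We first prove a large sieve inequality by the method of \cite{DK}. The eigenvalues $z_i$ attached to $b$ are units of logarithmic height $O(\log x)$ in the field cut out by $\rho_b$, which has bounded degree. So a given representation arises from only $O(x^\ep)$ elements of $\cB_t^*$.

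Suppose $\rho_{b_1}\not\cong\rho_{b_2}$. By Mackey's formula, $L(s,\rho_{b_1}\otimes\rho_{b_2})$ is a product of $L$-functions of nontrivial Hecke characters. It is entire, of conductor $O(x^{4r^2})$. It differs from $\sum_\fa\lambda_{b_1}(\fa)\lambda_{b_2}(\fa)|\fa|^{-s}$ by a factor which is holomorphic and $O(x^\ep)$ for $\Re s\geq3/4$. By the convexity bound, a smooth sum of $\lambda_{b_1}\lambda_{b_2}$ of length $U$ is $O(x^{r^2}U^{3/4})$. Duality now gives, for $U\leq x^{O(1)}$ and any coefficients $a_\fa$,
\begin{equation}\label{LS}
\sum_{b\in\cB_t^*}\Big|\sum_{|\fa|\leq U}a_\fa\lambda_b(\fa)\Big|^2\ll x^\ep(U+x^{8r^2})\sum_\fa|a_\fa|^2 .
\end{equation}

Let $\Sigma_b$ be the inner sum in the lemma, and let $j=20r$, so that $Q^j\geq x^{8r^2}$. Expand $\Sigma_b^j$ as a sum over $\fa_1,\dots,\fa_j$. Let $\fd_i$ be the product of the primes of $\fa_i$ that divide another $\fa_{i'}$. Then $\fd=\prod\fd_i$ is squarefull and $\fb=\prod\fa_i\fd_i^{-1}$ is squarefree. For fixed $\fd_1,\dots,\fd_j$, we get $O(x^\ep/|\fd|)$ times a sum $\sum a_\fb\lambda_b(\fb)/|\fb|$ over $|\fb|\geq Q^j/|\fd|$, with $a_\fb\ll x^\ep$ independent of $b$. By \eqref{LS} on dyadic ranges, this sum has norm $O(x^\ep|\fd|^{1/2})$ in $\ell^2(\cB_t^*)$. The sum of $|\fd|^{-1/2}$ over squarefull $\fd$ of norm $x^{O(1)}$ is $O(x^\ep)$. Hence $\sum_b|\Sigma_b|^{2j}\ll x^\ep$. H\"older's inequality gives $\sum_b|\Sigma_b|\ll V^{1-1/2j}x^\ep$, and $V\geq x^{r-2}$.
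\end{proof}

\subsection{Proof of Theorem \ref{th:trace}}
We may assume that $\cB_t$ is defined, as both sides vanish otherwise. By Proposition \ref{p:mass}, we must sum $w_J\Theta$ over $\cB_t^*$. An error is called \emph{small} if it is $O(x^{n/2}Vx^{-1/100+\ep})$. Put $R=x^{1/10}$ and $\eta_\fe=\prod_{\fp\mid\fe}\eta_\fp$.

\emph{Truncation.} Let $s\to1^+$ in $\prod_{\fp\notin S}(1+\lambda_b(\fp)|\fp|^{-s}+\eta_\fp(b))$. This gives
\[
\Theta(b)=\theta_S(b)\sum_\fe\eta_\fe(b)\mathcal L_\fe(1,b),\qquad \mathcal L_\fe(s,b)=\sum_{(\fa,\fe)=1}\lambda_b(\fa)|\fa|^{-s}.
\]
For $\Re s\geq3/4$, the function $\mathcal L_\fe(s,b)$ is $L(s,\rho_b)$ times a holomorphic factor of size $O((x|\fe|)^\ep)$. In particular $\mathcal L_\fe(1,b)\ll(x|\fe|)^\ep$. The ideal $(\fe,D(b))$ takes $O(x^\ep)$ values. So by Proposition \ref{p:local}(1), the terms with $|\fe|>R$ contribute $O(x^\ep/R)$ to $\Theta(b)$.

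For $|\fe|\leq R$, the convexity bound lets us replace $\mathcal L_\fe(1,b)$ by a smoothly truncated sum of length $x^{20r}$, with error $O(x^{-1})$. Since $\eta_\fe\ll x^\ep/|\fe|$, Lemma \ref{l:tail} removes the terms with $|\fa|>Q$. So with a small error we may replace $\Theta(b)$ by
\begin{equation}\label{trunc}
\sum_{|\fe|\leq R}\theta_S(b)\eta_\fe(b)\sum_{|\fa|\leq Q,\ (\fa,\fe)=1}\frac{\lambda_b(\fa)}{|\fa|}.
\end{equation}
This expression is defined, and is $O(x^\ep)$, for all $b\in\cO^r$. By Lemma \ref{l:generic} we may sum it over all of $\cB_t$.

\emph{Periodicity.} Fix $\fe$, and let $\fd(b)$ be the part of $D(b)$ supported on $S$ and $\fe$. There are $O(x^\ep)$ ideals of norm at most $x$ with this support. If $|\fd(b)|>R$ or $D(b)=0$, then $D(b)$ is divisible by one of them with norm between $R$ and $R^2$. All our boxes have size $\gg R^2$. So by Proposition \ref{p:local}(3), these $b$ form a proportion $O(R^{-1/10}x^\ep)$ of $\cB_t$. The same bound holds for their measure in $\widehat\cO^{r-1}$. We discard them with a small error.

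For each $\fd$ with $|\fd|\leq R$, Proposition \ref{p:local}(2) shows that $\theta_S\eta_\fe\mathbf 1_{\fd(b)=\fd}$ is periodic modulo $\fm=\fc\fe\fd^2$. We have $|\fm|\ll x^{3/10}$, and $\fm$ is prime to each $\fa$ in \eqref{trunc}.

\emph{Summation over $h$.} Fix $s_\pm$ and the class of $h$ modulo $\fm$. Insert \eqref{lambda}, and fix $\fa$ and a residue $y$ with $y^2-4$ prime to $\fa$. By \eqref{g}, the condition $g_b(y)\equiv0$ confines $h$ to one coset of
\[
\Lambda_{\fa,y}=\{h\in\fm\cO^m:\ h(y)\equiv0\bmod\fa\},
\]
which has covolume $|\fm|^m|\fa|$. Apply Lemma \ref{l:lattice} with $H\asymp x$ and $H'=|\fm|x^{1/2}$. To sum the errors we use
\begin{equation}\label{swap}
\sum_{|\fa|\leq Q}\frac1{|\fa|}\sum_{y\bmod\fa}N_{\Lambda_{\fa,y}}(H')\ll x^{m/2+\ep}.
\end{equation}
Indeed, the vector $h=0$ contributes $O(Q)$. There are $O(x^{m/2})$ other $h\in\fm\cO^m$ in the box. Each has fewer than $m$ roots modulo any prime not dividing its content, and so contributes $O(x^\ep)$.

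By \eqref{swap} the total error is $O(x^{n/2}(x/|\fm|)^mx^{-1/15+\ep})$. It remains small after we sum over the classes of $h$, over $s_\pm$, and over $\fd$ and $\fe$. The main term is
\[
|\fm|^{-m}\int w_J(t,h,s_+,s_-)\,dh\sum_{|\fa|\leq Q,\ (\fa,\fe)=1}\frac{\mu(\fa)}{|\fa|^2}.
\]

\emph{Completion.} For each real $h$, sum over $s_+$ and then over $s_-$ in classes modulo $\fm$. Lemma \ref{l:lattice}, in one variable and with $H'=|\fm|$, replaces these sums by integrals, again with a saving $x^{-1/15}$. Now sum over the classes and over $\fd$, and restore the discarded part of $\widehat\cO^{r-1}$. Up to a small error we obtain
\[
\int w_J\,db'\sum_{|\fe|\leq R}\int\theta_S\eta_\fe\,db'\sum_{|\fa|\leq Q,\ (\fa,\fe)=1}\frac{\mu(\fa)}{|\fa|^2}.
\]
By \eqref{mean}, both sums can be completed with a small error, and the result is $W_J(t)$. \qed

\section{The remainder term}\label{s:end}

For $\xi\in F$ let $\Ht(\xi)=\prod_v\max(1,|\xi|_v)$. There are $O(U^2)$ elements with $\Ht(\xi)\leq U$, and $|\xi_0|^{\pm1}\leq\Ht(\xi)$ for $\xi\neq0$.

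\begin{lemma}\label{l:c}
We have $c(\xi)\ll\Ht(\xi)^{-10}$. The bound remains true if a smooth function on $\SO(n)$ with bounded derivatives is inserted into the integral.
\end{lemma}
\begin{proof}
Split $K_S$ into cosets of a product subgroup. It then suffices to bound each local integral by $O(|\xi|_v^{-11})$ when $|\xi|_v>1$, uniformly in $v$.

The critical points of the trace on $\SO(n)$ are the involutions. For each even $a$, those with $a$ eigenvalues $-1$ form a Grassmannian. The Hessian is nondegenerate on its normal bundle, with $\binom a2$ positive and $\binom{n-a}2$ negative directions. The codimension is at least $n(n-2)/4$. Stationary phase settles the real places.

Let $|\xi|_\fp=q^j$ with $q=|\fp|$ and $\fp\notin S$. If $j\geq2$, average over the congruence subgroup of level $\fp^{\lceil j/2\rceil}$. This leaves only those $\gamma$ with $\gamma\equiv\gamma^{-1}$ modulo $\fp^{\lfloor j/2\rfloor}$ in the orthogonal group. The scheme of involutions is smooth, so they have measure $O(q^{-\lfloor j/2\rfloor N(N-2)/4})$. For $\fp\in S$ and large $j$, the same argument loses a constant.

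If $j=1$, work over the residue field, and let $e_1,\dots,e_{14}$ be a basis of a totally isotropic subspace. Averaging over the unipotent elements $1+\sum_{i\geq2}x_i\,e_1\wedge e_i$ leaves only those $\gamma$ with
\[
\ip{\gamma^{-1}e_1,e_i}=\ip{\gamma e_1,e_i}\qquad(2\leq i\leq14).
\]
The vector $\gamma e_1$ is proportional to $e_1$ with probability $O(q^{2-N})$. Given any other value of $\gamma e_1$, the vector $\gamma^{-1}e_1$ is uniformly distributed on an orbit of the stabilizer of $e_1$. By Witt's theorem this orbit has $\gg q^{N-2}$ elements. At most $q^{N-13}$ of them satisfy the thirteen conditions.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}(1)}
Lemma \ref{l:c} gives
\begin{equation}\label{conv}
\sum_{\xi\neq0}|c(\xi)|\,(|\xi_0|^{-1}+|\xi_0|^{-2})<\infty .
\end{equation}
So $P$ is almost periodic of mean zero, and it is real because $c(-\xi)=\overline{c(\xi)}$. The frequencies $\xi_0$ are distinct, so it remains to find one nonzero coefficient.

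Let $\xi$ be a large rational integer. Then $c(\xi)=I_n(\xi)I_{n+2}(\xi)^{\nu-1}$, where $I_n(\xi)=\int_{\SO(n)}e^{2\pi i\xi\tr u}\,du$. The leading term of $I_n(\xi)$ comes from the even $a$ closest to $n/2$. This $a$ is unique unless $n\equiv2\bmod4$. In that case two critical manifolds contribute, and $u\mapsto-u$ exchanges them. Their critical values are integers and their signatures are $\pm(n-1)$. Their joint contribution is thus a nonzero multiple of $\cos(\pi(n-1)/4)\neq0$. Hence $I_n(\xi)\neq0$ for large $\xi$, and the same holds for $I_{n+2}$. \qed

\subsection{Proof of Theorem \ref{th:main}(2)}
Let $H=x^{2\kappa}=x^{1/200}$ and $J=(y_1,y_2]\subset[x-2H,x+2H]$. The Fourier transform of $W_J$ at $\xi\in F$ is
\[
\int_{\cK^0}\mathbf e(\xi\tr g)\,dg\int_J\int_{\SO(n)}e^{2\pi i\xi_0(y+1/y+\tr u)}\,y^{n-1}\det(1-u/y)^2\,du\,dy .
\]
By Lemma \ref{l:c} this equals
\[
x^{n-1}c(\xi)\int_Je^{2\pi i\xi_0y}\,dy+O(H^2x^{n-2}\Ht(\xi)^{-9}).
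\]
We may therefore sum $W_J$ over $F$ by Poisson's formula. Only $O(H)$ values of $t$ contribute to either side of Theorem \ref{th:trace}, so
\begin{equation}\label{short}
\sum_{\substack{\gamma\ \mathrm{generic}\\ e^{\ell(\gamma)}\in J}}\ell_0(\gamma)
=x^{n-1}\big(y_2-y_1+P(y_2)-P(y_1)\big)+O(x^{n-1-\kappa}).
\end{equation}

Burger and Sarnak \cite{BS} proved that $s_1\leq n-1/2$. They state this for quadratic forms. Their proof restricts to an $F$-subgroup which is $\Spin(3,1)$ at $v_0$, and for a quaternionic skew-hermitian form a subspace of rank two provides such a subgroup. (See \cite{BC} for the stronger bound $s_1\leq n-1$.) Hence
\[
\Pi(y_2)-\Pi(y_1)=x^{n-1}(y_2-y_1)+O(Hx^{n-3/2}).
\]
We have $\Lambda(\gamma)=\ell_0(\gamma)(1+O(1/x))$ for $e^{\ell(\gamma)}\in J$, and the non-generic classes have positive weights. So \eqref{short} implies
\begin{equation}\label{mono}
\widetilde E(y_2)-\widetilde E(y_1)\geq x^{n-1}\big(P(y_2)-P(y_1)\big)-O(x^{n-1-\kappa}).
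\end{equation}

Let $\varrho=H/x$. Take $y_1=x$ and $y_2=xe^{\varrho\sigma}$, and average \eqref{mono} against a smooth probability density $\phi(\sigma)$ supported in $(0,1)$. The average of $\widetilde E(y_2)$ is $O(x^{n-3/2})$ by Corollary \ref{c:smooth}. The average of $P(y_2)$ is $O(1/H)$, by integration by parts and \eqref{conv}. Therefore $\widetilde E(x)\leq x^{n-1}P(x)+O(x^{n-1-\kappa})$. Taking $y_2=x$ and $y_1=xe^{-\varrho\sigma}$ gives the opposite inequality. Thus
\[
\widetilde E(x)=x^{n-1}P(x)+O(x^{n-1-\kappa}).
\]

Finally,
\[
\widetilde E(x)-E(x)=\sum_{e^{\ell(\gamma)}\leq x}\ell_0(\gamma)\,e^{-\ell(\gamma)}\tr u_\gamma+O(x^{n-2}).
\]
Holonomies equidistribute with a power saving \cite{SW,MMO}, so $\sum_{e^{\ell(\gamma)}\leq y}\ell_0(\gamma)\tr u_\gamma\ll y^{n-\delta}$ for some $\delta\in(0,\kappa]$. Partial summation gives $\widetilde E(x)-E(x)\ll x^{n-1-\delta}$, and the theorem follows. \qed

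\end{document}
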